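\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mf}{\mathfrak}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Spec}{Spec}

\title[Degenerations and PAC fields]{A short proof of Starr's theorem on
degenerations over PAC fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Starr's theorem provides a geometrically irreducible subscheme in a
degeneration of a separably rationally connected variety, when the
residue field contains an algebraically closed field. We deduce it from
the de Jong--Starr theorem by three applications of Hensel's lemma. The
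proof covers all prime regular DVRs, the setting of Starr's later work,
and in particular all equicharacteristic and all unramified DVRs. Starr's
original statement allows further ramified DVRs of mixed characteristic;
for those we only bound the number of geometric components. A separate
elementary argument shows that every perfect PAC field is $C_1$.
\end{abstract}

\maketitle

\section{Statement of results}\label{sec-sor}

Varieties with many rational curves tend to have points over $C_1$
fields. The basic examples are these.
\begin{enumerate}
\item[(i)] Over the function field of a curve over an algebraically
closed field, proper separably rationally connected varieties have
points, \cite{GHS}, \cite{dJS}.
\item[(ii)] Over a finite field, so do smooth, projective, rationally
chain connected varieties, \cite{Esn}.
\end{enumerate}
A field is \emph{PAC} if every geometrically integral variety over it has
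a rational point. Starr, \cite{Sta06}, used (i) to find points on
degenerations over perfect PAC fields containing an algebraically closed
field. The purpose of this article is to simplify that deduction.

For a DVR $R$, define a positive integer $e(R)$ as follows. If $R$
contains a field, put $e(R)=1$. If $R$ has mixed characteristic $(0,p)$,
let $e(R)$ be the least positive valuation of an element of the
completion $\widehat R$ that is algebraic over $\QQ_p$. Here uniformizers
of $R$ have valuation $1$.

\begin{thm}\label{thm-main}
Let $R$ be a DVR with $e(R)=1$. Suppose that its residue field $k$ is
perfect and PAC, and contains an algebraically closed field. If $X$ is a
proper $R$-scheme whose geometric generic fiber is separably rationally
connected in the sense of \cite{dJS}, then $X(k)\neq\emptyset$.
\end{thm}

\begin{rmk}\label{rmk-scope}
The condition $e(R)=1$ does not appear in \cite[Theorems 1.1 and
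1.5]{Sta06}, so in this respect \emph{we fall short of the statements
printed there}. The condition holds in equal characteristic and for
unramified DVRs. More generally, it holds for the \emph{prime regular}
DVRs over which Starr later formulated the theory, \cite[\S3]{Sta17}. In
mixed characteristic such a ring shares a uniformizer with a sub-DVR
having finite residue field, and the completion of that subring is finite
over $\ZZ_p$.

The argument of \cite{Sta06} appears to need a condition of this kind as
well. It extends a section over the normalization $\ol V$ of a base
change, and then regards the specialized section as a map on the fiber
product $\mathcal Z_H$. But normalization can replace that fiber product
by a nontrivial cover. For example, let $p$ be odd and let
$R=W(\ol\FF_p)[x]_{(p)}[\sqrt{px}]$, for which $e(R)=2$. Adjoining the
constant $\sqrt p$ enlarges the residue field from $\ol\FF_p(x)$ to
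$\ol\FF_p(\sqrt x)$. We know neither a proof of the unrestricted
statement nor a counterexample.
\end{rmk}

In residue characteristic $0$ the algebraically closed subfield is
unnecessary, by work of Koll\'ar for Fano varieties, \cite{Kol}, and of
Hogadi and Xu in general, \cite{HX}. Starr's application of
Theorem~\ref{thm-main}, for which unramified DVRs suffice, is the theorem
that a perfect PAC field containing an algebraically closed field is
$C_1$, \cite[Theorem 21.3.6(a)]{FJ}. That application also has a direct
proof, which needs no subfield in any characteristic.

\begin{thm}\label{thm-Ax}
Let $k$ be any field. Let $g_1,\dots,g_c\in k[x_0,\dots,x_n]$ be forms of
positive degrees $d_j$ with $\sum d_j\le n$. Their zero scheme in
$\PP^n_k$ contains a geometrically irreducible closed subscheme.
Consequently every perfect PAC field is $C_1$.
\end{thm}

This answers a question of Ax, \cite[Problem 3]{Ax}. In characteristic
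$0$ it is due to Koll\'ar, \cite{Kol}; we know of no earlier proof of the
general case. Its proof, at the end of the article, is independent of the
rest.

Theorem~\ref{thm-main} follows from a sharper statement, valid for every
DVR and without the PAC hypothesis.

\begin{thm}\label{thm-main2}
Let $R$ be a DVR whose residue field $k$ contains an algebraically closed
field. Let $X$ be a proper $R$-scheme whose geometric generic fiber is
separably rationally connected in the sense of \cite{dJS}. Then $X_k$
contains an integral closed subscheme $Y$ such that $Y\otimes_k\ol k$ has
at most $e(R)$ irreducible components. In particular, $Y$ is
geometrically irreducible if $e(R)=1$.
\end{thm}

The idea is to move the equations of $X$. After a harmless enlargement of
$k$, the completed fraction field of $R$ has a dense subfield of
transcendence degree $1$ over a complete field with algebraically closed
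residue field. We move the coefficients of $X$ into this subfield by a
field embedding close to the inclusion. The closed fiber is unchanged,
and the generic fiber is only base changed, so (i) applies to it.

This replaces the projective models, the Grassmannian of curve sections,
and the compactified algebraic space of sections in \cite{Sta06}. It also
avoids N\'eron desingularization, used in \cite[\S3]{Sta17}, and the
model theory of tame fields, used by Kartas, \cite[\S3]{Kar}, for residue
fields of transcendence degree $1$.

\medskip\noindent
\textbf{Acknowledgments.} The plan of reducing to a curve, applying
\cite{dJS} and specializing is Starr's. Primary extensions are used for
the $C_1$ problem in \cite{DJL} and \cite[\S21.3]{FJ}.
Lemma~\ref{lem-line} is a form of Bertini's theorem, proved by a familiar
power series argument, cf.\ \cite{Kal}. Lemma~\ref{lem-move} is a variant
of the approximation used to pass from function fields to Laurent series
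fields in \cite{Lang} and \cite[\S7]{CT}. Kartas, \cite[\S3]{Kar}, points
out that prime regularity serves to make extensions of constants totally
ramified.

The proof of Theorem~\ref{thm-Ax} imitates the construction of a minimal
log canonical center, \cite{Kaw}, using dimensions of jet schemes as in
\cite{Mus}. Rescaling the jets of a cone appears in \cite{EM}, and
letting jets collide is borrowed from the factorization structures of
\cite{BD}.

\section{Proofs}\label{sec-pfs}

\begin{defn}\label{defn-src}
A proper scheme over a field is \emph{separably rationally connected} if,
over an algebraic closure, it is integral and normal, and there is a
morphism from $\PP^1$ to its smooth locus along which the tangent bundle
is ample.
\end{defn}

This is the notion used in \cite{dJS}. It holds over a field if and only
if it holds over a given extension field. (To descend it, spread out the
rational curve and specialize; ampleness is an open condition.) The
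following is the only deep result that we use.

\begin{thm}[\cite{GHS}, \cite{dJS}]\label{thm-dJS}
A proper, separably rationally connected scheme over the function field
of a curve over an algebraically closed field has a rational point.
\end{thm}

In \cite{dJS} this is phrased for a proper, flat model over the smooth
projective curve. Such a model always exists by Nagata compactification.

\begin{defn}\label{defn-primary}
A field extension $k'/k$ is \emph{primary} if every element of $k'$ that
is separably algebraic over $k$ lies in $k$. Equivalently,
$\Spec(k'\otimes_k\ol k)$ is a single point, \cite[\S4.3]{EGA}.
\end{defn}

\begin{lem}\label{lem-line}
Let $k$ be a field containing an algebraically closed field $k_0$. There
is a primary extension $k'/k$ such that $k'$ is perfect and is algebraic
over a rational function field $f(t)$ with $f$ algebraically closed.
\end{lem}

\begin{proof}
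Let $a=(a_i)$ be a transcendence basis of $k/k_0$, possibly infinite or
empty. Take new indeterminates $t$ and $y=(y_i)$, and define $u=(u_i)$ by
$$
a_i=y_i+tu_i.
$$
The elements $t,y_i,u_i$ are algebraically independent over $k_0$. Inside
an algebraic closure of $k(y,t)$, let $f$ be the algebraic closure of
$k_0(y,u)$, and let $k'$ be the perfect closure of the compositum
$k\cdot f(t)$. Then $k'$ is algebraic over $f(t)$. The ring
$(k\cdot f(t))\otimes_k\ol k$ is a quotient of
$f(t)\otimes_{k_0(a)}\ol k$. So it suffices to show that $f(t)/k_0(a)$ is
primary.

Let $\alpha\in f(t)$ be separably algebraic over $k_0(a)$. After
multiplying it by a nonzero element of $k_0[a]$, we may assume that its
minimal polynomial is $P(a,T)$. Here $P\in k_0[Z,T]$ is irreducible and
monic in $T$, and $Z$ is a finite set of variables $Z_i$. Since
$k_0[a]\subset f[t]$ and $f[t]$ is integrally closed, $\alpha$ lies in
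$f[t]$. Its constant term $\alpha(0)$ is a root of the separable
polynomial $P(y,T)$, and so lies in the algebraic closure
$f_0\subset f$ of $k_0(y)$.

Hensel's lemma gives $\beta\in f_0[[Z]]$ with $P(y+Z,\beta)=0$ and
$\beta(0)=\alpha(0)$. By uniqueness of the lift of a simple root,
$\beta(tu)=\alpha$ in $f[[t]]$. Thus the homogeneous parts of $\beta$ of
degree greater than $\deg_t\alpha$ vanish at $u$. The $u_i$ are
algebraically independent over $f_0$, so $\beta$ is a polynomial. Hence
$T-\beta(Z-y)$ divides $P$ in $f_0[Z,T]$. But $P$ remains irreducible over
$f_0$, because $k_0$ is algebraically closed. So $P$ has degree $1$ in
$T$, and $\alpha\in k_0(a)$.
\end{proof}

The next two lemmas use Hensel's lemma in the following form. Over a
complete discretely valued field, let $y$ be a simple root of a monic
polynomial and let $U$ be a neighborhood of $y$. Then every sufficiently
close monic polynomial of the same degree has a root in $U$.

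\begin{lem}\label{lem-dense}
Let $R$ be a DVR with residue field $k$, and let $k',f,t$ be as in
Lemma~\ref{lem-line}. There is a complete DVR $R'\supset R$, with the same
uniformizer and with residue field $k'$, whose fraction field $K'$
contains
\begin{enumerate}
\item[(i)] a complete subfield $F$ with residue field $f$, having an
element of valuation $e(R)$, and
\item[(ii)] an element $\tau$, transcendental over $F$, such that the
algebraic closure $L$ of $F(\tau)$ in $K'$ is dense in $K'$.
\end{enumerate}
\end{lem}

\begin{proof}
Every extension of $k$ is the residue field of a DVR containing $R$ and
having the same uniformizer $\pi$, \cite[Theorem 29.1]{Mat}. Complete
such a ring to obtain $R'$. We use the structure theorems for complete
DVRs with perfect residue field, \cite[II, \S\S4--5]{Ser}. In both cases
below, $\tau$ lifts $t$ and is therefore transcendental over $F$.

In equal characteristic, $R'=k'[[\pi]]$. Take $F=f((\pi))$ and $\tau=t$.
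Then $L$ contains the dense subfield $k'(\pi)$.

In mixed characteristic, $R'$ is finite over the Witt ring $W(k')$.
Choose $\theta\in\widehat R\subset R'$ of valuation $e(R)$ and algebraic
over $\QQ_p$. Take $F=W(f)[1/p](\theta)$. It is finite over $W(f)[1/p]$,
so it satisfies (i). Let $\tau$ be the Teichm\"uller lift of $t$. The ring
$L\cap W(k')$ contains $W(f)$ and the Teichm\"uller lifts of all
$t^{1/p^j}$. Its residue field therefore contains the perfect field
$f(t^{1/p^\infty})$, over which $k'$ is separably algebraic. By Hensel's
lemma this residue field is all of $k'$. As $p\in L$, it follows that
$L\cap W(k')$ is dense in $W(k')$.

Now approximate the minimal polynomial of $\pi$ over $W(k')$ by a monic
polynomial with coefficients in $L$. A root near $\pi$ is a uniformizer
of $R'$ lying in $L$. Since $L$ contains a uniformizer and a
representative of every residue class, it is dense.
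\end{proof}

\begin{lem}\label{lem-move}
Let $R'$ be a complete DVR with fraction field $K'$. Let $L$ be an
uncountable dense subfield that is algebraically closed in $K'$. For
every finitely generated subring $A\subset R'$, there is an injective
homomorphism $\phi\colon A\to L\cap R'$ congruent to the inclusion modulo
the maximal ideal of $R'$.
\end{lem}

\begin{proof}
Choose a uniformizer $\pi\in L$. Let $Q$ be the subfield it generates,
and let $E=Q(A)\subset K'$. The extension $E/Q$ is separably generated.
In characteristic $p$ this is Mac Lane's criterion: $\pi$ is not a $p$th
power in $E$, so $E$ is linearly disjoint from $Q^{1/p}=Q(\pi^{1/p})$
over $Q$. Thus $E=Q(x,y)$, where $x=(x_1,\dots,x_n)$ is algebraically
independent over $Q$, and $y$ is a simple root of its minimal polynomial
$P(x,T)\in Q(x)[T]$. Write finitely many generators of $A$ as $h_j(x,y)$
with $h_j\in Q(x)[T]$.

Every ball in $K'$ meets $L$ in an uncountable set, whereas a finitely
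generated field has countable algebraic closure. So we can successively
choose $x_1',\dots,x_n'\in L$, algebraically independent over $Q$, with
$x'$ as close to $x$ as we wish. Then $P(x',T)$ has a root $y'\in K'$ as
close to $y$ as we wish. This root is algebraic over $L$, hence lies in
$L$. The assignment $(x,y)\mapsto(x',y')$ defines a $Q$-embedding of
fields $\phi\colon E\to L$. By continuity, for close enough choices every
$h_j(x',y')-h_j(x,y)$ lies in $\pi R'$. Restrict $\phi$ to $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main2}]
Put $e=e(R)$, and take $k',R',K',F,\tau,L$ from Lemmas~\ref{lem-line}
and~\ref{lem-dense}. The field $L$ is uncountable, since $F$ is. Write
$X=X_A\otimes_AR$ with $X_A$ proper over a finitely generated subring
$A\subset R$, \cite[8.8.2, 8.10.5]{EGA}. Take $\phi$ from
Lemma~\ref{lem-move}, and set
$$
X'=X_A\otimes_{A,\phi}R'.
$$
Because $\phi$ is congruent to the inclusion, the closed fiber of $X'$ is
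$X_k\otimes_kk'$.

Inside an algebraic closure of $K'$, let $M$ be the field generated by
$\ol F(\tau)$ and $\phi(A)$. Since $\phi(A)\subset L$, it is finite over
$\ol F(\tau)$, so it is the function field of a curve over $\ol F$.
Because $\phi$ is injective, both $X_A\otimes_{A,\phi}M$ and the generic
fiber of $X$ arise from the generic fiber of $X_A$ by field extension.
Hence $X_A\otimes_{A,\phi}M$ is separably rationally connected, and
Theorem~\ref{thm-dJS} gives it an $M$-point. It follows that $X'$ has a
point over $K''=K'F_1$ for some finite extension $F_1/F$, say of degree
$d$.

The degree of any finite extension of a complete discretely valued field
is the product of its ramification index and its residue degree,
\cite[II, \S2]{Ser}. As $f$ is algebraically closed, $F_1/F$ has
ramification index $d$. So $F_1$ contains an element of valuation $e/d$,
the valuation being normalized on $K'$. Therefore $K''/K'$ has
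ramification index at least $d/e$ and degree at most $d$. Its residue
field $k''$ thus satisfies $[k'':k']\le e$.

By the valuative criterion of properness, the $K''$-point of $X'$
specializes to a $k''$-point of the closed fiber. This gives a
$k$-morphism $\Spec k''\to X_k$. Let $Y$ be the reduced closure of its
image. Since $k'/k$ is primary, $\Spec(k''\otimes_k\ol k)$ has at most
$e$ points. It surjects onto $\Spec(k(Y)\otimes_k\ol k)$, which is the set
of generic points of $Y\otimes_k\ol k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The subscheme $Y$ of Theorem~\ref{thm-main2} is reduced and geometrically
irreducible. Since $k$ is perfect, $Y$ is geometrically integral. Since
$k$ is PAC, $Y(k)\neq\emptyset$.
\end{proof}

We finish with the independent argument for the $C_1$ property. It
singles out one prime ideal by a rule that is visibly Galois invariant.

\begin{proof}[Proof of Theorem~\ref{thm-Ax}]
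In this proof, \emph{ideal} means a homogeneous ideal of
$\ol k[x_0,\dots,x_n]$ contained in $\mf m=(x_0,\dots,x_n)$. For an ideal
$I$ and integers $1\le r\le m$, put
\begin{align*}
J_m&=\{x\in(\ol k[t]/t^m)^{n+1} : g_j(x)=0\text{ for all }j\},\\
J_m(I,r)&=\{x\in J_m : h(x)\equiv0\bmod t^r\text{ for all }h\in I\}.
\end{align*}
These are closed cones in a vector space over $\ol k$. Let
$\delta=\sup_m(\dim J_m)/m$, which is at most $n+1$. Define
$$
w(I)=\inf_{1\le r\le m}\frac{\delta m-\dim J_m(I,r)}{r}\ \ge\ 0,
$$
and call $I$ \emph{null} if $w(I)=0$. An ideal contained in a null ideal
is null. Taking $r=m$ shows that $(g_1,\dots,g_c)$ is null. We prove three
further properties.

\smallskip
(i) \emph{The ideal $\mf m$ is not null.} Let
$C\subset(\ol k[t]/t^m)^{n+1}$ be the cone of all $y$ with $t^ry\in J_m$.
Multiplication by $t^r$ maps $C$ onto $J_m(\mf m,r)$, with fibers of
dimension $(n+1)r$. On $C$ we have $t^{rd_j}g_j(y)=0$, so only the last
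$rd_j$ coefficients of $g_j(y)$ can be nonzero. Thus $J_m$ is cut out in
$C$ by at most $nr$ homogeneous equations of positive degree. Hence
$$
\delta m\ge\dim J_m\ge\dim C-nr=\dim J_m(\mf m,r)+r,
$$
and $w(\mf m)\ge1$.

\smallskip
(ii) \emph{If $II'$ is null, then $I$ or $I'$ is null.} Orders of
vanishing add, so
$$
J_m(II',r)\subset J_m(I,\lceil r/2\rceil)\cup J_m(I',\lceil r/2\rceil).
$$
This gives $\min(w(I),w(I'))\le2w(II')$.

\smallskip
(iii) \emph{If $I$ and $I'$ are null, then so is $I+I'$.} Fix
$1\le r\le m$ and $1\le r'\le m'$, and put $N=r'm+rm'$. Choose distinct
elements $a_1,\dots,a_{r'},b_1,\dots,b_r$ of $\ol k$. For $s\in\ol k$ put
$$
P_s=\prod_{i=1}^{r'}(t-sa_i),\qquad Q_s=\prod_{i=1}^{r}(t-sb_i).
$$
Let $Z_s$ consist of the $(n+1)$-tuples $x$ of polynomials of degree less
than $N$ such that
$$
P_s^mQ_s^{m'}\mid g_j(x),\qquad P_s^r\mid h(x),\qquad Q_s^{r'}\mid h'(x)
$$
for all $j$, all $h\in I$ and all $h'\in I'$. The divisors are monic in
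$t$, so these are closed conditions on $(s,x)$. Each $Z_s$ is a cone, so
its dimension is its local dimension at the origin. By semicontinuity of
fiber dimension, $\dim Z_0\ge\dim Z_s$ for general $s$.

Now $Z_0=J_N(I+I',rr')$. For $s\ne0$, the Chinese remainder theorem gives
$Z_s\cong J_m(I,r)^{r'}\times J_{m'}(I',r')^{r}$. Therefore
$$
\frac{\delta N-\dim J_N(I+I',rr')}{rr'}\le
\frac{\delta m-\dim J_m(I,r)}{r}+\frac{\delta m'-\dim J_{m'}(I',r')}{r'},
$$
and $w(I+I')\le w(I)+w(I')$.

\smallskip
By (iii) and the ascending chain condition, there is a largest null ideal
$\mf p$. It contains every $g_j$, it is prime by (ii), and it differs from
$\mf m$ by (i). So it defines a nonempty irreducible closed subset of the
zero locus of the $g_j$ in $\PP^n_{\ol k}$. Each
$\sigma\in\operatorname{Aut}(\ol k/k)$ carries $J_m(I,r)$
homeomorphically onto $J_m(\sigma I,r)$, and hence preserves $\mf p$. The
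closed subset therefore descends to a reduced, geometrically irreducible
closed subscheme of the zero scheme of the $g_j$ over $k$. When $k$ is
perfect and PAC, this subscheme has a $k$-point.
\end{proof}

\end{document}
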